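# APPROXIMATION OF TAME ANALYTIC MAPS ON SEMIALGEBRAIC SETS WITH ARBITRARY SINGULARITIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a global Artin approximation theorem that needs no compactness and no hypothesis on singularities. Let $X$ be any semialgebraic set, and let $f$ be an analytic map near $X$ which is definable in some o-minimal structure. If $f$ satisfies on $X$ a system of semialgebraic equations and inequalities, then it is a limit of Nash maps that satisfy the same system on the whole of $X$. For equations on a compact Nash manifold this is the theorem of Coste, Ruiz and Shiota. The proof rests on two structure results: (i) *countably many definable analytic functions on a connected open set lie in an excellent regular ring of analytic functions*, and (ii) *every definable analytic map into a semialgebraic set factors through a Nash manifold*. Among the consequences is a Positivstellensatz for definable analytic functions in every dimension.

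## 1. Introduction

Approximation by Nash functions becomes difficult when the approximating map must satisfy singular equations. Two kinds of results are available. The first allows non-compact domains and restricts the singularities. Efroymson [Ef] and Shiota [Sh] approximated differentiable semialgebraic maps into Nash manifolds. Baro, Fernando and Ruiz [BFR, Thm. 1.7] treated maps from Nash sets with monomial singularities into monomial crossings, and Carbone and Fernando [CF] treated targets with corners. Some restriction is unavoidable there, because a differentiable map can pass from one branch of the target to another.

The second kind starts from an *analytic* map, allows all singularities, and requires compactness. Its model is the theorem of Coste, Ruiz and Shiota [CRS], a global form of Artin's theorem [Ar]: *analytic solutions of Nash equations on a compact Nash manifold are limits of Nash solutions*. See [Le] for the complex analogue and [FQS] for variants. Coste and Shiota [CS] later extended its main consequences for Nash sheaves to non-compact manifolds, but not the approximation theorem itself. Here we prove that theorem on arbitrary semialgebraic sets, with inequalities as well as equations, for all analytic maps that are tame in the sense of o-minimality.

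A *Nash function* on an open semialgebraic set is an analytic function with semialgebraic graph. Following [BFR], a function on a semialgebraic set $X\subset\mathbb R^n$ is *Nash* if it has a Nash extension to an open semialgebraic neighborhood of $X$. An expansion of the real field is *o-minimal* if its definable subsets of $\mathbb R$ are finite unions of points and intervals [vdD].

**Definition 1.1.** An analytic map on an open set $\Omega\subset\mathbb R^n$ is *tame* if it is definable, with parameters, in some o-minimal expansion of the real field. A map on a semialgebraic set is *tame analytic* if it is the restriction of a tame analytic map on an open neighborhood.

Examples are the analytic maps that are globally subanalytic or definable in $\mathbb R_{\rm an,exp}$, and the Pfaffian maps on $\mathbb R^n$. Every map that is analytic near a compact semialgebraic set is tame on that set. Thus our main result, proved in (7.2), contains the theorem of [CRS].

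**Theorem 1.2.** *Let $X\subset\mathbb R^n$ and $S\subset\mathbb R^n\times\mathbb R^p$ be semialgebraic sets. Let $f:\Omega\to\mathbb R^p$ be a tame analytic map on an open neighborhood of $X$ such that $(x,f(x))\in S$ for all $x\in X$. Let $K\subset\Omega$ be compact, $\nu\in\mathbb N$ and $\varepsilon>0$. Then there is a Nash map $g$ on an open semialgebraic neighborhood of $X\cup K$ such that*
$$(x,g(x))\in S\ \text{ for all }x\in X,\qquad |\partial^\alpha(g-f)|<\varepsilon\ \text{ on }K\text{ for }|\alpha|\le\nu .$$

Approximation in the Whitney topology is impossible in general (Remark 8.4). However, any semialgebraic control at infinity can be included in $S$. Suitable choices of $S$ give at once the following counterpart of the absolute and relative results of [BFR].

**Corollary 1.3.** *Every tame analytic map $f:X\to Y$ between semialgebraic sets can be approximated, in the sense of Theorem 1.2, by Nash maps $g:X\to Y$. Moreover:*

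(i) *If $f$ is semialgebraic on a semialgebraic set $X_0\subset X$, we can take $g=f$ on $X_0$.*

(ii) *If $|f-h|<\delta$ on $X$, with $h$ and $\delta$ semialgebraic, we can take $|g-h|<\delta$ on $X$.*

The singularities and the inequalities are removed by a global version of Płoski's parametrization theorem [Pl], which we prove in (6.1).

**Theorem 1.4.** *Let $S\subset\mathbb R^p$ be semialgebraic and let $f:\Omega\to S$ be a tame analytic map on an open set $\Omega\subset\mathbb R^n$. Then $f=\pi\circ\sigma$, where $\sigma:\Omega\to T$ is an analytic map into a Nash manifold and $\pi:T\to S$ is a Nash map.*

As in [CRS], the manifold $T$ comes from Popescu's theorem [Po], which concerns noetherian rings. On a compact manifold the analytic functions form a noetherian ring, by Frisch's theorem [Fr]. On a non-compact one they do not. Rings of definable analytic functions were studied in low dimension by Fujita and Shiota [FS], but a general o-minimal structure provides no Weierstrass division. We therefore leave the structure and prove the following substitute for Frisch's theorem (see (5.1)). We write $\mathcal O(\Omega)$ for the ring of analytic functions on $\Omega$ and $\mathcal O_a$ for the ring of germs at $a$.

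**Theorem 1.5.** *Let $\Omega\subset\mathbb R^n$ be a connected open set. Any countable family of analytic functions on $\Omega$ that are definable in one o-minimal structure lies in a subring $\Lambda\subset\mathcal O(\Omega)$, stable under partial derivatives, such that:*

(i) *$\Lambda$ is an excellent regular noetherian ring.*

(ii) *The homomorphism $\Lambda\to\mathcal O_a$ is regular for every $a\in\Omega$.*

(iii) *An element of $\Lambda$ belongs to an ideal $J\subset\Lambda$ as soon as it belongs to $J\mathcal O_a$ for every $a\in\Omega$.*

We build $\Lambda$ by adjoining solutions of linear equations, supplied by Cartan's Theorem B. These solutions need not be definable, and their zero sets may have infinitely many connected components. In Section 3 we isolate a finiteness property that tolerates this. In Section 4, the core of the paper, we show that a *generic* solution preserves it. Sections 5 to 7 contain the proofs of the three theorems, and Section 8 gives applications.

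Section 3 draws on Tougeron's topologically noetherian algebras [To], and on the generic constancy of Hironaka's diagram as used in [BM] and [ET]. The idea that generic functions satisfy no unexpected differential relations appears in Le Gal's work [LG]. The published results that we use are collected in Section 2.

## 2. Preliminaries

All Nash manifolds are affine. We use freely triangulations, Hardt's triviality theorem, and the Tietze theorem for locally closed semialgebraic sets [BCR, 9.2.1, 9.3.2, 2.6.9]. From o-minimality we need that a definable set has finitely many connected components, all definable [vdD].

### 2.A. Nash functions.

**Fact 2.A.1** ([Ef], [Sh, II.4.1]). *Let $W\subset\mathbb R^n$ be open and semialgebraic, let $h:W\to\mathbb R$ be semialgebraic of class $\mathcal C^\nu$, $\nu\ge0$, and let $\delta:W\to(0,\infty)$ be continuous and semialgebraic. There is a Nash function $g$ on $W$ with $|\partial^\alpha(g-h)|<\delta$ for $|\alpha|\le\nu$.*

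**Fact 2.A.2.** *Let $T\subset\mathbb R^n\times\mathbb R^m$ be a Nash manifold whose projection to $\mathbb R^n$ is a submersion. There are an open semialgebraic neighborhood $U$ of $T$ and a Nash retraction $\eta:U\to T$ that preserves the first $n$ coordinates.*

Indeed, consider the Nash manifold of triples $(x,y,v)$, where $(x,y)\in T$ and $v\in\mathbb R^m$ is normal at $y$ to the fiber $T_x$. The map $(x,y,v)\mapsto(x,y+v)$ is a local diffeomorphism along $v=0$ and maps that set homeomorphically onto $T$. By [BFR, Lem. 9.2] it restricts to a diffeomorphism between open semialgebraic neighborhoods. Its inverse gives $\eta$.

### 2.B. Analytic and formal division.

An open subset of $\mathbb R^n$ has a basis of conjugation invariant Stein neighborhoods in $\mathbb C^n$, and on these Cartan's Theorems A and B hold ([Ca], [Gr]). We write $\hat h_x\in\mathbb R[[\xi]]$, $\xi=(\xi_1,\dots,\xi_n)$, for the Taylor series of $h$ at $x$. The Taylor homomorphism $\mathcal O_x\to\mathbb R[[\xi]]$ is faithfully flat.

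Order the monomials in $\xi$ first by degree and then lexicographically. The *initial term* of a series is its least non-zero term.

**Fact 2.B.1** (Hironaka's division, see [BM]). *Let $D$ be a domain and let $G_1,\dots,G_t\in D[[\xi]]$ have initial terms $\xi^{\alpha_1},\dots,\xi^{\alpha_t}$. Put $\Delta_l=(\alpha_l+\mathbb N^n)\setminus\bigcup_{i<l}(\alpha_i+\mathbb N^n)$. Every $F\in D[[\xi]]$ can be written uniquely as*
$$F=\sum_lQ_lG_l+\rho(F),$$
*where $\alpha_l+\operatorname{supp}Q_l\subset\Delta_l$ and $\operatorname{supp}\rho(F)$ meets no $\Delta_l$. All the summands have order at least $\operatorname{ord}F$.*

By uniqueness, the remainder $\rho$ is linear and commutes with homomorphisms of coefficient domains.

### 2.C. Regular homomorphisms.

A homomorphism of noetherian $\mathbb Q$-algebras is *regular* if it is flat and has regular fibers. This property is stable under base changes of finite type. The rings $\mathcal O_a$ are excellent.

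**Fact 2.C.1** ([Ma, 32.2, 32.4], [EGA, 6.12.4]). *A regular noetherian $\mathbb Q$-algebra $\Lambda$ is excellent if:*

(a) *each localization at a maximal ideal admits a regular local homomorphism into an excellent local ring, and*

(b) *for each prime $\mathfrak p$ there is $u\notin\mathfrak p$ such that $(\Lambda/\mathfrak p)[1/u]$ is regular.*

**Fact 2.C.2** ([Po]). *A regular noetherian algebra over a field $k$ of characteristic zero is a filtered colimit of smooth $k$-algebras of finite type.*

**Fact 2.C.3** ([Te, §1.1]). *Let $\Lambda$ be an excellent regular domain containing $\mathbb Q$, and let $0\ne h\in\Lambda$. There is a projective morphism $\mathcal Z\to\operatorname{Spec}\Lambda$, which is an isomorphism over $\{h\neq0\}$, such that $\mathcal Z$ is regular and, in each of its local rings, $h$ is a unit times a monomial in a regular system of parameters.*

## 3. Admissible rings of analytic functions

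In Sections 3 to 5, $\Omega\subset\mathbb R^n$ is a connected open set. A *differential ring* is a **countable** $\mathbb Q$-subalgebra $A\subset\mathcal O(\Omega)$ that is stable under partial derivatives. We denote by $Z(J)$ the zero set of $J\subset A$, and by $I_A(E)$ the ideal of the elements of $A$ that vanish on $E\subset\Omega$. For $u\in A$ we put $E_u=\{x\in E:u(x)\ne0\}$.

A non-empty set $E\subset\Omega$ is *$A$-pure* if each element of $A$ either vanishes on $E$ or has nowhere dense zero set in $E$. Then $I_A(E)$ is prime, and every non-empty open subset of $E$ is pure with the same ideal. A point $a\in E$ is *generic* if $I_A(a)=I_A(E)$. Since $A$ is countable, Baire's theorem shows that generic points are dense in every pure manifold.

Let $g=(g_1,\dots,g_c)\in A^c$ and let $\Delta$ be a $c\times c$ minor of its Jacobian matrix, with $\Delta=1$ if $c=0$. The connected components of the analytic manifold
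$$N(g,\Delta)=\{g_1=\dots=g_c=0,\ \Delta\neq0\}$$
will be called *leaves* of $A$. A leaf $L$ is pure, by the Identity Principle. It is open in $Z(I_A(L))$, because $Z(I_A(L))_\Delta\subset N(g,\Delta)$. There are countably many leaves, and we denote by $\mathcal P(A)$ the set of their ideals.

A *Jacobian system* of a prime ideal $\mathfrak p\subset A$ is a pair $(g,\Delta)$ as above with all $g_i\in\mathfrak p$, $\Delta\notin\mathfrak p$, and $c$ as large as possible. After renumbering, $\Delta$ is the minor with respect to $x_1,\dots,x_c$. For $j>c$ consider the derivation
$$\delta_jh=\det\frac{\partial(g_1,\dots,g_c,h)}{\partial(x_1,\dots,x_c,x_j)} .$$
The maximality of $c$ gives $\delta_j\mathfrak p\subset\mathfrak p$. On $N(g,\Delta)$ the functions $x_{c+1},\dots,x_n$ are local coordinates, and the $\delta_j/\Delta$ are the coordinate vector fields.

**Lemma 3.1.** *Let $(g,\Delta)$ be a Jacobian system of $\mathfrak p$ and let $L$ be a component of $N(g,\Delta)$.*

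(i) *If $L$ meets $Z(\mathfrak p)$, then $L\subset Z(\mathfrak p)$.*

(ii) *If $L$ meets a pure set $E$ with ideal $\mathfrak p$, then $I_A(L)=\mathfrak p$.*

*Proof.* At a point of $L\cap Z(\mathfrak p)$, all iterated $\delta$-derivatives of any $h\in\mathfrak p$ vanish. Hence $h|_L=0$, which is (i). In (ii) we have $E_\Delta\subset N(g,\Delta)$, so $L\cap E$ is a non-empty open subset of $E$. Therefore $I_A(L)\subset\mathfrak p$, and (i) gives the other inclusion. $\square$

An ultrafilter $\mathcal U$ on the set $\Omega$ defines the prime ideal $\mathfrak p_{\mathcal U}=\{h\in A:Z(h)\in\mathcal U\}$.

**Definition 3.2.** A differential ring $A$ is *admissible* if every ultrafilter $\mathcal U$ on $\Omega$ contains an $A$-pure set with ideal $\mathfrak p_{\mathcal U}$.

**Proposition 3.3.** *A differential ring whose elements are definable in one o-minimal structure is admissible.*

*Proof.* Let $\mathfrak p=\mathfrak p_{\mathcal U}$ and take a Jacobian system $(g,\Delta)$ of $\mathfrak p$. The set $N(g,\Delta)$ belongs to $\mathcal U$ and has finitely many components, so one of them, $L$, belongs to $\mathcal U$. Clearly $I_A(L)\subset\mathfrak p$. For the converse let $h\in A$ with $h|_L\ne0$.

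We claim that the order of $h|_L$ at the points of $L$ is bounded. For $a\in L$ and $v\in\mathbb R^{n-c}$, let $\gamma$ be the germ of arc in $L$ through $a$ whose last coordinates are $(a_{c+1},\dots,a_n)+tv$. If $h\circ\gamma\neq0$, its order is
$$\lim_{t\to0^+}\frac{t\,(h\circ\gamma)'(t)}{(h\circ\gamma)(t)} .$$
As $a$ and $v$ vary, these limits form a definable set of integers, hence a finite set. For general $v$ the limit is the order of $h|_L$ at $a$, and the claim follows.

Thus $h$ and finitely many of its iterated $\delta$-derivatives have no common zero on $L$. If $h$ were in $\mathfrak p$, all these functions would be in $\mathfrak p$. Their common zero set would then belong to $\mathcal U$, and so it would meet $L$. Hence $h\notin\mathfrak p$, and $I_A(L)=\mathfrak p$. $\square$

**Lemma 3.4.** *Let $A$ be admissible.*

(i) *For every ultrafilter $\mathcal U$ we have $\mathfrak p_{\mathcal U}\in\mathcal P(A)$ and $Z(\mathfrak p_{\mathcal U})\in\mathcal U$.*

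(ii) *If an element $u(\mathfrak p)\notin\mathfrak p$ is chosen for each $\mathfrak p\in\mathcal P(A)$, finitely many of the sets $Z(\mathfrak p)_{u(\mathfrak p)}$ cover $\Omega$.*

(iii) *For each $\mathfrak p\in\mathcal P(A)$ there is $u\notin\mathfrak p$ such that $Z(\mathfrak p)_u$ is a pure analytic manifold with ideal $\mathfrak p$.*

*Proof.* (i) Let $E\in\mathcal U$ be pure with ideal $\mathfrak p_{\mathcal U}$. Then $Z(\mathfrak p_{\mathcal U})\supset E$. The manifold of a Jacobian system of $\mathfrak p_{\mathcal U}$ belongs to $\mathcal U$, so it meets $E$, and Lemma 3.1(ii) applies.

(ii) Otherwise some ultrafilter $\mathcal U$ contains the complements of all these sets. By (i) it also contains the set corresponding to $\mathfrak p_{\mathcal U}$, a contradiction.

(iii) Let $(g,\Delta)$ be a Jacobian system of $\mathfrak p$. By Lemma 3.1(i), $Z(\mathfrak p)_\Delta$ is a union of components of $N(g,\Delta)$. Let $B$ be the union of those among them whose ideal is not $\mathfrak p$.

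Suppose $B_v\ne\varnothing$ for every $v\notin\mathfrak p$. Some ultrafilter contains all these sets, and its ideal is $\mathfrak p$. So $B$ meets a pure set with ideal $\mathfrak p$, against Lemma 3.1(ii). Hence $B_v=\varnothing$ for some $v\notin\mathfrak p$, and we take $u=v\Delta$. The set $Z(\mathfrak p)_u$ is non-empty because $\mathfrak p$ is the ideal of a leaf. $\square$

On such sets, ideals behave uniformly. For an ideal $J\subset A$, let $\hat J_x\subset\mathbb R[[\xi]]$ be the ideal generated by the Taylor series at $x$ of its elements.

**Lemma 3.5.** *Let $A$ be a differential ring, $\mathfrak p$ a prime ideal and $J$ any ideal. There are $u\notin\mathfrak p$, elements $\varphi_1,\dots,\varphi_s\in J$ and an integer $\lambda\geq0$ such that for every $x\in Z(\mathfrak p)_u$:*

(a) $J\mathcal O_x=(\varphi_1,\dots,\varphi_s)\mathcal O_x$.

(b) $\hat J_x\cap(\xi)^{r+\lambda}\subset(\xi)^r\hat J_x$ *for all* $r\ge0$.

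*Proof.* Let $\kappa$ be the fraction field of $A/\mathfrak p$, and consider the homomorphism
$$A\to\kappa[[\xi]],\qquad h\mapsto\hat h=\sum_\alpha(\partial^\alpha h\bmod\mathfrak p)\,\frac{\xi^\alpha}{\alpha!}.$$
Let $\hat J$ be the ideal generated by the image of $J$. By Dickson's lemma there are $G_1,\dots,G_t\in\hat J$, with initial coefficients $1$, such that the initial term of every non-zero element of $\hat J$ is divisible by that of some $G_l$. The remainder $\rho$ of the division by the $G_l$ then vanishes on $\hat J$.

Write $G_l=\sum_ic_{li}\hat\varphi_i$ with $\varphi_i\in J$. Truncating the $c_{li}$ in high degree does not change the initial term of $G_l$. So we may assume that $c_{li}\in D[\xi]$, where $D=(A/\mathfrak p)[1/u]$ for some $u\notin\mathfrak p$.

A point $x\in Z(\mathfrak p)_u$ gives a homomorphism $D\to\mathbb R$. It carries $\hat h$ to $\hat h_x$, and $G_l$ to a series $G_{l,x}\in(\hat\varphi_{1,x},\dots,\hat\varphi_{s,x})$ with the same initial term. Let $\rho_x$ be the remainder of the division by the $G_{l,x}$. From $\rho(\xi^\alpha\hat\varphi)=0$ we get $\rho_x(\xi^\alpha\hat\varphi_x)=0$ for all $\alpha$ and all $\varphi\in J$. As $\rho_x$ is linear and does not lower orders, it vanishes on $\hat J_x$.

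Thus every $F\in\hat J_x$ equals $\sum Q_lG_{l,x}$ with $\operatorname{ord}Q_l\ge\operatorname{ord}F-\lambda$, where $\lambda=\max_l\operatorname{ord}G_l$. This gives (b), and also (a) by faithful flatness. $\square$

## 4. Generic solutions of linear equations

We now enlarge an admissible ring by solving one linear equation. Property (ii) below is what will allow us to do this infinitely many times.

**Proposition 4.1.** *Let $A$ be admissible, and let $\psi,\varphi_1,\dots,\varphi_s\in A$ satisfy $\psi\in(\varphi_1,\dots,\varphi_s)\mathcal O_x$ for all $x\in\Omega$. Then the equation*
$$\varphi_1b_1+\dots+\varphi_sb_s=\psi\tag{$*$}$$
*has a solution $b\in\mathcal O(\Omega)^s$ such that:*

(i) *the differential ring $A'$ generated by $A$ and $b_1,\dots,b_s$ is admissible, and*

(ii) *two leaves of $A$ with the same ideal in $A$ have the same ideal in $A'$.*

*Proof.* *Step 1. Free Taylor coefficients.* Let $y=(y_{i\alpha})$ be variables that stand for the Taylor coefficients of $b_1,\dots,b_s$. Let $\mathcal E_r(x)$ be the affine space of $r$-jets of formal solutions of $(*)$ at $x$. It is non-empty, and $\mathcal E_{r+1}(x)\to\mathcal E_r(x)$ is onto.

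Fix $\mathfrak p\in\mathcal P(A)$ and let $\kappa$ be the fraction field of $A/\mathfrak p$. Choose $u\notin\mathfrak p$ and $\lambda$ so that both Lemma 3.4(iii) and Lemma 3.5, for $J=(\varphi_1,\dots,\varphi_s)$, hold. Let $x\in Z(\mathfrak p)_u$. The error of a solution of $(*)$ modulo $(\xi)^{r+1+\lambda}$ lies in $\hat J_x$, hence in $(\xi)^{r+1}\hat J_x$. So such an approximate solution has the $r$-jet of an exact one. Therefore $\mathcal E_r(x)$ is a projection of the solution set of a finite linear system whose coefficients are the values at $x$ of fixed elements of $A$.

Perform Gaussian elimination on this system over $\kappa$, which we may regard as a subfield of $\mathbb R$ by evaluating at a generic point. We obtain a multiple $u_r\notin\mathfrak p$ of $u$ and a set $w^{(r)}$ of $e_r$ *free* variables of order $\le r$. Each of the other variables of order $\le r$ is expressed as an affine function of $w^{(r)}$ with coefficients in $(A/\mathfrak p)[1/u_r]$. These expressions describe $\mathcal E_r(x)$ for every $x$ in
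$$N_r=Z(\mathfrak p)_{u_r}.$$
Since $\mathcal E_{r+1}\to\mathcal E_r$ is onto, we can arrange that $w^{(r)}\subset w^{(r+1)}$, and then the expressions for different $r$ agree. We also take $u_{r+1}$ to be a multiple of $u_r$.

Put $w=\bigcup_rw^{(r)}$. Substitution gives a homomorphism $A[y]\to\kappa[w]$, $P\mapsto\bar P$. For an analytic solution $b$ and $P\in A[y]$, let $P[b]\in\mathcal O(\Omega)$ be the function obtained by putting $y_{i\alpha}=\partial^\alpha b_i/\alpha!$. These functions are the elements of $A'$. The free Taylor coefficients of $b$ define maps
$$\gamma_r:N_r\to N_r\times\mathbb R^{e_r},\qquad x\mapsto(x,w^{(r)}_b(x)),$$
and $P[b]=\bar P\circ\gamma_r$ on $N_r$ if $P$ has order $\le r$.

*Step 2. Choice of $b$.* Let $F_1,\dots,F_c,H\in A[w^{(r)}]$, where $H$ is a multiple of a $c\times c$ minor of $\partial F/\partial w$. The set
$$V=\{F_1=\dots=F_c=0,\ H\ne0\}\subset N_r\times\mathbb R^{e_r}$$
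is an analytic submanifold of codimension $c$, and $V\to N_r$ is a submersion. Whenever $Q\in A[w^{(r)}]$ has nowhere dense zero set in $V$, cover that zero set by countably many submanifolds of $V$ of positive codimension. Letting $\mathfrak p,r,F,H,Q$ vary, and including the manifolds $V$ themselves, we get countably many submanifolds $W$. We claim that *$b$ can be chosen so that each of them is transversal to the corresponding map $\gamma_r$.*

Take a conjugation invariant Stein neighborhood $\tilde\Omega$ of $\Omega$ on which $\psi$ and the $\varphi_i$ are holomorphic and $(*)$ is locally solvable. Let $\mathcal B$ be the space of holomorphic solutions on $\tilde\Omega$ that commute with conjugation. It is non-empty by Theorem B. It is a closed affine subspace of a Fréchet space, hence a Baire space.

Let $x\in N_r$. By Theorem A and flatness, finitely many global relations among the $\varphi_i$, which we can take to commute with conjugation, generate all formal relations at $x$. Multiplying them by polynomials, we find a finite dimensional space $\Theta$ of such relations for which $\theta\mapsto w^{(r)}_\theta(x')$ is onto at $x'=x$. It is then onto for all $x'$ in a neighborhood $N^x$ of $x$ in $N_r$. Thus for each $b\in\mathcal B$ the map
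$$N^x\times\Theta\to N^x\times\mathbb R^{e_r},\qquad(x',\theta)\mapsto(x',w^{(r)}_{b+\theta}(x'))$$
is a submersion.

Write $W$ as a countable union of compact sets, each lying over some $N^x$. Transversality to $W$ at the points of one of these compact sets is an open condition on $b$. It is dense by the parametric transversality theorem. Baire's theorem proves the claim.

We fix such a $b$. For every $V$ as above we then have:

(4.1.1) *The set $\gamma_r^{-1}(V)$ is empty or a submanifold of $N_r$ of codimension $c$. If $Q\in A[w^{(r)}]$ has nowhere dense zero set in $V$, then $Q\circ\gamma_r$ has nowhere dense zero set in $\gamma_r^{-1}(V)$.*

*Step 3. Pure sets for $A'$.* Let $\mathfrak q$ be a prime ideal of $\kappa[w^{(r)}]$ of height $c$. As $\kappa$ has characteristic zero, there are $F_1,\dots,F_c\in\mathfrak q$ and a multiple $H\notin\mathfrak q$ of a $c\times c$ minor of $\partial F/\partial w$ such that $H\mathfrak q\subset(F_1,\dots,F_c)$. Clear denominators, lift the coefficients to $A$, form $V$ as in Step 2, and put $E=\gamma_r^{-1}(V)$. We claim:

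(4.1.2) *If $E\ne\varnothing$, then $c\le n$. For $P\in A[y]$ of any order, $P[b]$ vanishes on $E$ if $\bar P\in\mathfrak q\kappa[w]$, and has nowhere dense zero set in $E$ otherwise.*

The bound on $c$ follows from (4.1.1). An element of $A\setminus\mathfrak p$ has nowhere dense zero set in $N_r$. The same holds in $V$, because $V\to N_r$ is open, and in $E$ by (4.1.1). In particular $E\cap N_{r'}$ is open and dense in $E$ for $r'\ge r$. This is the set attached, by the same $F$ and $H$, to the prime ideal $\mathfrak q\kappa[w^{(r')}]$. So we may assume that $P$ has order $\le r$. After multiplying by an element of $A\setminus\mathfrak p$, we may also assume that $\bar P$ is represented by some $Q\in A[w^{(r)}]$.

If $\bar P\in\mathfrak q$, then $vHQ\in(F_1,\dots,F_c)$ modulo $\mathfrak p$ for some $v\notin\mathfrak p$. Hence $Q$ vanishes on $V$.

Now let $\bar P\notin\mathfrak q$, and suppose that $Q$ vanishes on a non-empty open subset of $V$. That subset meets the fiber $V_a$ over some generic point $a\in N_r$. Evaluation at $a$ embeds $\kappa$ in $\mathbb R$, and $V_a\subset\mathbb R^{e_r}$ is a manifold of dimension $e_r-c$ on which $\mathfrak q$ vanishes. But the zero set of $\mathfrak q+(\bar P)$ has dimension less than $e_r-c$, a contradiction. So $Q$ has nowhere dense zero set in $V$, and (4.1.1) completes the proof of the claim.

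*Step 4. Proof of* (i). Let $\mathcal U$ be an ultrafilter and let $\mathfrak p$ be its ideal in $A$. By Lemma 3.4(i), $\mathfrak p\in\mathcal P(A)$ and all the $N_r$ belong to $\mathcal U$. The polynomials $Q\in\kappa[w]$ such that $Q(x,w_b(x))=0$ on a set of $\mathcal U$ form a prime ideal $\mathfrak Q$. Note that $Z(P[b])\in\mathcal U$ if and only if $\bar P\in\mathfrak Q$.

Apply Step 3 to $\mathfrak q_r=\mathfrak Q\cap\kappa[w^{(r)}]$. The resulting set $E$ belongs to $\mathcal U$, so $\mathfrak q_r$ has height at most $n$. Each strict inclusion $\mathfrak q_r\kappa[w^{(r+1)}]\subsetneq\mathfrak q_{r+1}$ raises the height. Consequently $\mathfrak Q=\mathfrak q_r\kappa[w]$ for large $r$. For such an $r$, (4.1.2) says that $E$ is $A'$-pure and that its ideal is the ideal of $\mathcal U$ in $A'$.

*Step 5. Proof of* (ii). For $\mathfrak p\in\mathcal P(A)$, apply Step 3 with $r=0$, $\mathfrak q=0$ and $H=1$. It shows that $N_0$ is $A'$-pure. A leaf $L$ of $A$ with ideal $\mathfrak p$ is open in $Z(\mathfrak p)$ and meets $N_0$. So $L\cap N_0$ is a non-empty open subset of both $L$ and $N_0$. Since $L$ is also a leaf of $A'$, we get $I_{A'}(L)=I_{A'}(N_0)$, which depends only on $\mathfrak p$. $\square$

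## 5. Noetherian rings of analytic functions

**(5.1)** *Proof of Theorem 1.5.* The differential ring $A_0$ generated by the given functions is admissible, by Proposition 3.3. Applying Proposition 4.1 repeatedly, we build admissible rings $A_0\subset A_1\subset\cdots$, and we put $\Lambda=\bigcup_jA_j$. Each $A_j$ is countable, so a diagonal enumeration lets us treat every equation $(*)$ with coefficients in $\Lambda$ that is solvable in all the rings $\mathcal O_x$. Thus assertion (iii) of the theorem holds for finitely generated ideals.

*Step 1. $\Lambda$ is admissible.* Let $\mathcal U$ be an ultrafilter, $\mathfrak p$ its ideal in $\Lambda$, and $\mathfrak p_l=\mathfrak p\cap A_l$. Choose $A_l$-pure sets $E_l\in\mathcal U$ with ideals $\mathfrak p_l$. A Jacobian system $(g,\Delta)$ of $\mathfrak p$ lies in some $A_j$, and it is a Jacobian system of $\mathfrak p_l$ for all $l\ge j$.

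Let $E\in\mathcal U$ be the union of the components of $N(g,\Delta)$ that meet $E_j$. By Lemma 3.1(ii) they all have the ideal $\mathfrak p_j$ in $A_j$. By Proposition 4.1(ii) and induction, they share one ideal in $A_l$ for each $l\ge j$. One of them meets $E_l$, so that ideal is $\mathfrak p_l$. Hence they all have the ideal $\mathfrak p$ in $\Lambda$, and $E$ is $\Lambda$-pure with ideal $\mathfrak p$.

*Step 2. $\Lambda$ is noetherian.* Let $J\subset\Lambda$ be an ideal. By Lemmas 3.5(a) and 3.4(ii), there is a finitely generated ideal $J_0\subset J$ with $J_0\mathcal O_x=J\mathcal O_x$ for all $x\in\Omega$. By construction of $\Lambda$ we get $J=J_0$. This also proves (iii) in full.

*Step 3. $\Lambda$ is regular and $\Lambda\to\mathcal O_a$ is flat.* Let $\mathfrak m$ be a maximal ideal with Jacobian system $(g,\Delta)$. By (iii), $Z(\mathfrak m)\neq\varnothing$. If $a\in Z(\mathfrak m)$, then $I_\Lambda(a)=\mathfrak m$ and so $\Delta(a)\ne0$. Lemma 3.1(i) then gives $\mathfrak m\mathcal O_a=(g)\mathcal O_a$. If $a\notin Z(\mathfrak m)$, then $\mathfrak m^2\mathcal O_a=\mathcal O_a$. Hence $\mathfrak m=(g)+\mathfrak m^2$ by (iii), and $\mathfrak m\Lambda_{\mathfrak m}=(g)\Lambda_{\mathfrak m}$ by Nakayama's lemma.

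Fix $a\in Z(\mathfrak m)$. Let $G$ be a form of degree $d$ over $\Lambda_{\mathfrak m}$ with $G(g)\in\mathfrak m^{d+1}\Lambda_{\mathfrak m}$. Since the $g_i$ are part of a coordinate system at $a$, the coefficients of $G$ vanish at $a$. So the graded ring of $\Lambda_{\mathfrak m}$ is a polynomial ring in the $g_i$. Thus $\Lambda_{\mathfrak m}$ is regular with parameters $g$, and $\Lambda$ is regular.

It remains to treat flatness at an arbitrary point $a\in\Omega$, whose ideal $\mathfrak p=I_\Lambda(a)$ need not be maximal. Let now $(g,\Delta)$ be a Jacobian system of $\mathfrak p$. By Lemma 3.1(i), $\mathfrak p\mathcal O_a=(g)\mathcal O_a$. We will see in Step 4 that $\mathfrak p\Lambda_{\mathfrak p}=(g)\Lambda_{\mathfrak p}$, as we already know when $\mathfrak p$ is maximal. Whenever this equality holds, $g$ is a regular system of parameters of $\Lambda_{\mathfrak p}$, because $\Delta$ is a unit. It is also a regular sequence in $\mathcal O_a$. The Koszul complex gives $\operatorname{Tor}_1^{\Lambda_{\mathfrak p}}(\Lambda_{\mathfrak p}/\mathfrak p\Lambda_{\mathfrak p},\mathcal O_a)=0$, and the local criterion of flatness applies. For the moment we thus have flatness at the zeros of maximal ideals.

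*Step 4. The fibers.* Let $a\in\Omega$ and let $\mathfrak Q$ be a prime ideal of $\mathcal O_a$. Put $R=(\mathcal O_a)_{\mathfrak Q}$ and $\mathfrak p=\mathfrak Q\cap\Lambda$, and let $(g,\Delta)$ be a Jacobian system of $\mathfrak p$. We claim:

(5.1.1) $\mathfrak pR=(g)R$.

Let $h\in\mathfrak p$, and extend $g$ and $h$ holomorphically near $a$. Let $Y$ be an irreducible representative of a complex irreducible component of the zero germ of $\mathfrak Q$. A germ of $\mathcal O_a$ vanishes on $Y$ exactly when it belongs to $\mathfrak Q$. So $g$, $h$ and all iterated $\delta$-derivatives of $h$ vanish on $Y$, while $\Delta$ does not.

Near each point of $Y\setminus\{\Delta=0\}$ the function $h$ therefore vanishes on the complex manifold $\{g=0\}$, and so it belongs to the ideal $(g)$. Thus the coherent ideal $((g):h)$ does not vanish on the germ of $Y$ at $a$. Its stalk at $a$ is generated by real germs, so one of them lies outside $\mathfrak Q$. This proves (5.1.1).

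Any prime $\mathfrak p$ of $\Lambda$ lies in a maximal ideal $\mathfrak m$, and $\Lambda_{\mathfrak m}\to\mathcal O_a$ is faithfully flat for $a\in Z(\mathfrak m)$. So $\mathfrak p$ is the contraction of some $\mathfrak Q\subset\mathcal O_a$, and (5.1.1) descends to

(5.1.2) $\mathfrak p\Lambda_{\mathfrak p}=(g)\Lambda_{\mathfrak p}$ *for every Jacobian system $(g,\Delta)$ of every prime $\mathfrak p$.*

By Step 3, $\Lambda\to\mathcal O_a$ is now flat for all $a\in\Omega$. By (5.1.1) the local rings of its fibers have the form $R/(g)$. These are regular, since $R$ is regular and $\Delta$ is a unit of $R$. This proves (ii).

*Final arrangement.* By (5.1.2), for each prime $\mathfrak p$ there is a multiple $u\notin\mathfrak p$ of $\Delta$ with $\mathfrak p\Lambda[1/u]=(g)\Lambda[1/u]$. Then $(\Lambda/\mathfrak p)[1/u]$ is regular, by the same Jacobian argument. So $\Lambda$ is excellent by Fact 2.C.1. $\square$

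## 6. Factorization through Nash manifolds

If $S$ is an algebraic set, Theorem 1.4 follows directly from Theorem 1.5 and Popescu's theorem. To keep inequalities as well, we first make them monomial.

**(6.1)** *Proof of Theorem 1.4.* The set $\Omega$ has finitely many connected components. We may treat them separately and take the disjoint union of the resulting manifolds, multiplied by affine spaces to equalize dimensions. So assume that $\Omega$ is connected.

Let $S$ be described by sign conditions on polynomials $P_1,\dots,P_s$, and let $k\subset\mathbb R$ be the field generated by their coefficients. Theorem 1.5 gives a ring $\Lambda$ that contains $k$ and the components of $f$. Put $h_j=P_j(f)$, and let $h$ be the product of the non-zero $h_j$.

*Step 1.* Let $\mathcal Z\subset\mathbb P^d_\Lambda$ be given by Fact 2.C.3. Cover $\mathcal Z$ by finitely many affine open sets on which the irreducible components of the divisor of $h$ have equations $z_1,z_2,\dots$. On each of these charts, every non-zero $h_j$ is a unit times a monomial in the $z_i$. At each point, the $z_i$ that vanish there are part of a regular system of parameters.

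By Fact 2.C.2, $\Lambda$ is a filtered colimit of smooth $k$-algebras $B$. By the limit theorems of [EGA, §8] we can choose $B\to\Lambda$ so that:

(a) $f$ is the image of some $\pi\in B^p$, and $P_j(\pi)=0$ whenever $h_j=0$.

(b) $\mathcal Z=\mathcal Z_B\times_B\Lambda$ for a closed subscheme $\mathcal Z_B\subset\mathbb P^d_B$. The map $\mathcal Z_B\to\operatorname{Spec}B$ is an isomorphism over $\{h_B\neq0\}$, where $h_B$ is the product of the $P_j(\pi)$ with $h_j\ne0$.

(c) The covering by charts, the functions $z_i$, the units and the monomial identities are defined on $\mathcal Z_B$.

The real points of $\operatorname{Spec}B$ form a smooth real algebraic set, on which $\pi$ is a polynomial map. The homomorphism $B\to\Lambda$ is an analytic map $\sigma$ from $\Omega$ into that set, and $\pi\circ\sigma=f$. Let $T'$ be the connected component that contains $\sigma(\Omega)$. It suffices to prove:

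(6.1.1) *For every $a\in\Omega$, the set $\pi^{-1}(S)$ is a neighborhood of $\sigma(a)$ in $T'$.*

Indeed, we can then take for $T$ the interior of $\pi^{-1}(S)$ in $T'$.

*Step 2.* Suppose that $t_\mu\to\sigma(a)$ in $T'$ and $\pi(t_\mu)\notin S$. Since $h_B\circ\sigma=h\ne0$, the set $\{h_B\ne0\}$ is dense in $T'$. The projection of $\mathcal Z_B(\mathbb R)$ is proper and its image contains this set, so its image contains $T'$. Passing to a subsequence, we lift the $t_\mu$ to points $\zeta_\mu\in\mathcal Z_B(\mathbb R)$ that converge to a point $\zeta$ over $\sigma(a)$.

Choose a chart containing $\zeta$, and let $z_1,\dots,z_e$ be the $z_i$ that vanish at $\zeta$. By (a) and (c), near $\zeta$ the signs of all the $P_j(\pi)$ are determined by those of $z_1,\dots,z_e$. We may assume that the signs $\epsilon_i\in\{-1,0,1\}$ of $z_i(\zeta_\mu)$, $i\le e$, do not depend on $\mu$.

*Step 3.* Let $\mathcal Z^{\rm an}\subset\Omega\times\mathbb P^d(\mathbb R)$ be the real analytic space defined by the equations of $\mathcal Z$. It is the pullback of $\mathcal Z_B(\mathbb R)$ by $\sigma$, and $a$ and $\zeta$ determine a point $\omega$ of it.

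By Theorem 1.5(ii), the morphism $\mathcal Z\times_\Lambda\mathcal O_a\to\mathcal Z$ is regular. So the local ring of $\mathcal Z\times_\Lambda\mathcal O_a$ at $\omega$ is regular, and $z_1,\dots,z_e$ are part of a regular system of parameters in it. This ring has the same completion as the analytic local ring of $\mathcal Z^{\rm an}$ at $\omega$. Hence $\mathcal Z^{\rm an}$ is a manifold near $\omega$, and $z_1,\dots,z_e$ are part of a coordinate system.

Therefore there are points of $\mathcal Z^{\rm an}$, arbitrarily close to $\omega$, at which $z_1,\dots,z_e$ have the signs $\epsilon_1,\dots,\epsilon_e$. Let $x\in\Omega$ be the projection of such a point, taken close enough to $\omega$. For large $\mu$, each $P_j$ has the same sign at $f(x)$ as at $\pi(t_\mu)$. Thus $f(x)\notin S$, a contradiction. $\square$

## 7. Approximation for maps

After Theorem 1.4 we are left with a section of a Nash submersion. That section is not tame, so we cannot approximate it near infinity. We keep it on a large compact set and rebuild it elsewhere. Given $U\subset\mathbb R^n\times\mathbb R^m$, a *section* will mean a continuous map from a subset of $\mathbb R^n$ to $\mathbb R^m$ whose graph lies in $U$.

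**Proposition 7.1.** *Let $U\subset\mathbb R^n\times\mathbb R^m$ be open and semialgebraic. Let $s_0$ be a smooth section on an open neighborhood $\Omega$ of a semialgebraic set $X$, and let $K\subset\Omega$ be compact. Then there are Nash sections, each defined on an open semialgebraic neighborhood of $X\cup K$, that are arbitrarily $\mathcal C^\nu$ close to $s_0$ on $K$.*

*Proof.* Enlarging $X$, we may assume that it contains a compact semialgebraic neighborhood $K'$ of $K$ in $\Omega$.

*Step 1. A compact core.* By Hardt's theorem and triangulation, we identify $X$ semialgebraically with a union of open simplices of a finite complex, so that $K'$ is a subcomplex and $U$ is semialgebraically trivial over each of these open simplices. Let $C$ be the full subcomplex of the barycentric subdivision spanned by the barycenters that lie in $X$. It is compact, and $K'\subset C\subset X$.

For $x\in X$ and $t\in[0,1]$, take the barycentric coordinates of $x$ in the subdivision. Multiply those of the vertices outside $X$ by $1-t$ and normalize. This defines a point $x_t$ in the same open simplex of the original complex as $x$. The map $(x,t)\mapsto x_t$ is continuous and semialgebraic, $x_0=x$, $x_1\in C$, and $x_t=x$ for $x\in C$.

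Choose a polynomial map $P$ that is $\mathcal C^\nu$ close to $s_0$ on $C$. It is a section on an open semialgebraic neighborhood of $C$. We extend this section over the open simplices of $X$, one at a time, in order of increasing dimension.

*Step 2. Extension over one simplex.* Let $D$ be the union of $C$ and the simplices already treated; it is closed in $X$. Let $s$ be a semialgebraic section on an open neighborhood $V$ of $D$ in $\mathbb R^n$, and let $\tau$ be the next simplex. The semialgebraic set
$$B=\{(x,t)\in X\times[0,1]:\ x_{t'}\notin V\text{ for some }t'\in[t,1]\}$$
is closed in $X\times[0,1]$. It is disjoint from $X\times\{1\}$ and from $D\times[0,1]$. Take a continuous semialgebraic function $\chi_0:X\to[0,1]$ that is $0$ near $D$ and is $1$ on $\{x:(x,0)\in B\}$. Put
$$\theta(x)=\chi_0(x)\Big(1-\tfrac12\min\{1,\operatorname{dist}((x,1),B)\}\Big),\qquad\rho(x)=x_{\theta(x)}.$$
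If $(x,0)\notin B$, the whole path $x_t$ lies in $V$. If $(x,0)\in B$, then $\chi_0(x)=1$ and $(x,\theta(x))\notin B$. In both cases $\rho(x)\in V$, so $\rho(\tau)\subset\tau\cap V$. Moreover $\rho$ is the identity on $X\cap V'$ for some open semialgebraic set $V'$ with $D\subset V'\subset V$.

Through the trivialization of $U$ over $\tau$, sections over subsets of $\tau$ are continuous maps into a fixed fiber. Composing $s|_{\tau\cap V}$ with $\rho$ in this sense gives a semialgebraic section $s'$ on $\tau$ that equals $s$ on $\tau\cap V'$. As $\tau$ is locally closed, $s'$ extends to a continuous semialgebraic map on an open neighborhood of $\tau$.

The open set $G=\mathbb R^n\setminus(\overline D\setminus V')$ contains $X$, and $\overline D\cap G$ and $G\setminus V'$ are disjoint closed subsets of it. Let $\chi:G\to[0,1]$ be continuous and semialgebraic, equal to $1$ near the first and to $0$ near the second. Then $\chi s+(1-\chi)s'$ is well defined, continuous and semialgebraic on an open neighborhood of $D\cup\tau$. It equals $s$ near $D$ and $s'$ on $\tau$. Since $U$ is open, it is a section on a smaller open semialgebraic neighborhood.

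*Final arrangement.* We end with a semialgebraic section $s_1$ on an open semialgebraic set $W\supset X$, equal to $P$ on $K'$. Let $\delta(x)$ be the minimum of $1$ and the distance from $(x,s_1(x))$ to the complement of $U$. By Fact 2.A.1 there is a Nash map $s_2$ on $W$ with $|s_2-s_1|<\delta/2$.

Let $\beta:W\to[0,1]$ be a $\mathcal C^\nu$ semialgebraic function that is $1$ near $K$ and has support in $K'$. Then $s_3=\beta P+(1-\beta)s_2$ is of class $\mathcal C^\nu$, equals $P$ near $K$, and satisfies $|s_3-s_1|<\delta/2$. By Fact 2.A.1 again, there are Nash maps within $\delta/2$ of $s_3$ that are arbitrarily $\mathcal C^\nu$ close to it on $K$. These are the required sections. $\square$

**(7.2)** *Proof of Theorem 1.2.* The tame analytic map $x\mapsto(x,f(x))$ sends $\Omega$ into the semialgebraic set
$$S'=S\cup\big((\mathbb R^n\setminus X)\times\mathbb R^p\big).$$
Theorem 1.4 gives a Nash manifold $T$, a Nash map $(\pi_1,\pi_2):T\to S'$ and an analytic map $\sigma:\Omega\to T$ with $\pi_1\circ\sigma=\operatorname{id}$ and $\pi_2\circ\sigma=f$.

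The first identity shows that $\pi_1$ is a submersion along $\sigma(\Omega)$. Shrinking $T$, we may assume that it is a submersion everywhere. Replacing $T$ by the graph of $\pi_1$, we have $T\subset\mathbb R^n\times\mathbb R^m$, the map $\pi_1$ is the first projection, and $\sigma(x)=(x,s_0(x))$.

Let $\eta:U\to T$ be the retraction of Fact 2.A.2, and let $s$ be a Nash section of $U$ given by Proposition 7.1. Put
$$g(x)=\pi_2\big(\eta(x,s(x))\big).$$
This is a Nash map on an open semialgebraic neighborhood of $X\cup K$. Since $\eta$ preserves $x$, the point $(x,g(x))$ lies in $S'$, and so it lies in $S$ when $x\in X$. Finally, $f(x)=\pi_2(\eta(x,s_0(x)))$. Hence $g$ is $\mathcal C^\nu$ close to $f$ on $K$ when $s$ is $\mathcal C^\nu$ close to $s_0$ there. $\square$

## 8. Applications

Theorem 1.2 turns tame analytic identities with Nash data into Nash identities, with the same number of terms. The following are instances, obtained by writing the stated condition as the set $S$.

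**Corollary 8.1.** *Let $X$, $Y$ and $Z$ be semialgebraic sets.*

(i) *If a Nash function on $X$ equals $f_1^2+\dots+f_q^2$ for a tame analytic map $(f_1,\dots,f_q)$, then it is a sum of $q$ squares of Nash functions on $X$.*

(ii) *If a Nash map from a semialgebraic subset of $X$ into $Y$ has a tame analytic extension $X\to Y$, then it has a Nash extension $X\to Y$.*

(iii) *If a Nash map $X\to Z$ has a tame analytic lifting through a semialgebraic map $Y\to Z$, then it has a Nash lifting.*

Theorem 1.4 carries results in the opposite direction. Hilbert's 17th problem was solved for analytic functions on compact manifolds in [Ru], and for definable analytic functions in low dimension in [FS].

**Corollary 8.2.** *Let $(f,g_1,\dots,g_s)$ be a tame analytic map on a connected Nash manifold $M$, and suppose that $f\ge0$ on $\{g_1\ge0,\dots,g_s\ge0\}$. Then*
$$af=f^{2e}+b$$
*for some $e\in\mathbb N$, where $a$ and $b$ are finite sums of products of the $g_i$ and of squares of analytic functions on $M$. In particular, a non-negative tame analytic function on $M$ is a finite sum of squares of meromorphic functions.*

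*Proof.* Compose with a Nash tubular retraction onto $M$, and apply Theorem 1.4 to the set $S$ of those $(y_0,\dots,y_s)$ such that $y_0\ge0$ or $y_i<0$ for some $i\geq1$. We get Nash functions $\pi_0,\dots,\pi_s$ on $T$ with $\pi_0\ge0$ on $\{\pi_1\ge0,\dots,\pi_s\ge0\}$. The Positivstellensatz for Nash functions [BCR, §8.6] gives the stated identity for the $\pi_i$, and we pull it back by $\sigma$. If $s=0$ and $f\ne0$, then $a\ne0$ and $f=a(f^{2e}+b)/a^2$. $\square$

The presence of inequalities in Theorem 1.2 also yields a classification statement in the spirit of [BFR, Thm. 1.8].

**Corollary 8.3.** *Let $X\subset\mathbb R^n$ and $Y\subset\mathbb R^p$ be compact semialgebraic sets. Suppose that a bijection $X\to Y$ and its inverse extend to analytic maps $F$ and $G$ on neighborhoods. Then $X$ and $Y$ are Nash diffeomorphic.*

*Proof.* The map $\Phi(x,y)=\big(x-G(y+F(x)),\,y+F(x)\big)$ is an analytic open embedding of a neighborhood of $X'=X\times\{0\}$, and it maps $X'$ onto $Y'=\{0\}\times Y$. Apply Theorem 1.2 to $\Phi$ on a compact semialgebraic neighborhood $K$ of $X'$, with $S=\{(z,z'):z\in X'\Leftrightarrow z'\in Y'\}$. A Nash map that is sufficiently $\mathcal C^1$ close to $\Phi$ near $K$ embeds the interior of $K$ onto an open set containing $Y'$. By the choice of $S$, it maps $X'$ onto $Y'$. $\square$

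**Remark 8.4.** We finish with the limits of these results.

(1) Theorem 1.2 fails for the semialgebraic Whitney topology, even without equations. A semialgebraic function $g$ on $(0,1)^2$ with $|g(x,y)-\sin x|<y$ would make $\sin|_{(0,1)}$ semialgebraic.

(2) Analyticity cannot be weakened to definable smoothness. Let $\theta(t)=e^{-1/t}$ for $t>0$ and $\theta(t)=0$ otherwise. The map $t\mapsto(\theta(t),\theta(-t))$ takes values in $\{y_1y_2=0\}$, while every Nash map from $\mathbb R$ into that set stays in one axis.

(3) Theorem 1.5 fails for arbitrary analytic functions. If $f\ne0$ is analytic on $\mathbb R$ and has zeros of unbounded order, the ideals $(f,f',\dots,f^{(j)})$ do not stabilize. We make no claim about Theorem 1.2 for analytic maps that are not tame. Nor do we claim that the map $\sigma$ of Theorem 1.4, or the squares in Corollary 8.2, are definable.
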